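\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=3.2cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pat}{\mathbf{p}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{int}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Quadratic-linear duality and torsion in the homology of pure surface braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
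The ordered configuration spaces of the plane have torsion-free homology, and those of the sphere have only torsion of order two. We prove that on an orientable surface of positive genus, closed or punctured, every finite abelian group occurs in the integral homology of the ordered configuration spaces. The torsion classes are explicit tori, and we detect them with a two-step nilpotent group related to the quadratic-linear dual of the usual rational model. For the torus, $2$-torsion is already present with six points, and in each degree at least three it grows faster than the Betti number.
\end{abstract}

\section{Introduction}

This paper is about torsion in the integral homology of $\Conf_n(S)$, the space of $n$ distinct labelled points on a connected orientable surface $S$ of finite type. Unless $S$ is the sphere, this space is aspherical \cite{FN}, so its homology is that of the pure braid group of $S$. There are three cases.
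\begin{itemize}
\item If $S$ is a punctured sphere, then $\Conf_n(S)$ is the complement of a hyperplane arrangement, and its homology is torsion-free by the work of Arnold \cite{Arn} and of Orlik and Solomon \cite{OS}.
\item If $S$ is the sphere and $n\geq3$, then there is torsion, and all of it has order two \cite{FZ}.
\item If $S$ has positive genus, then the rational cohomology is computed by a differential graded algebra (DGA) with nonzero differential \cite{Bez,Kri,Tot}. Cirici and Horel \cite{CH} have recently constructed tame $\ell$-adic models. The integral homology is not known.
\end{itemize}
We settle the question of whether the homology is torsion-free in the third case. To our knowledge, no torsion had been found there, for any surface or any number of points. The unordered configuration spaces do have torsion \cite{BCT,BS}, but they have it for the plane as well, so this gives no indication of the answer.

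Let $S$ have genus $g\geq1$, and let $k\geq2$ be any integer. We prove that
$$H_d(\Conf_n(S),\Z)\ \supseteq\ (\Z/k)^{\binom{n-2}{2d-gk}}
\qquad\text{whenever}\qquad d>gk+\max\left\{gk,\tbinom{k+1}{2}\right\}$$
(Theorem \ref{mainthm}). Thus every finite abelian group occurs, and there is no prime for which the mod $p$ Betti numbers always agree with the rational ones. The same theorem produces torsion in the complements of graphic arrangements on $S$. Nothing similar happens for linear arrangements, or for the complexified toric arrangements studied by d'Antonio and Delucchi \cite{dAD}.

We obtain a stronger result at the prime two (Theorem \ref{twothm}). For the torus $T$, it shows that $H_3(\Conf_6(T),\Z)$ has an element of order two. It also shows that for $d\geq3$, the $2$-torsion of $H_d(\Conf_n(T),\Z)$ has rank at least $\binom{n-1}{2d-1}$. Pagaria \cite{Pag} proved that the Betti number grows only like $n^{2d-2}$, so almost all of the mod $2$ homology comes from torsion (Corollary \ref{toruscor}).

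Part of our method resembles the work of Bibby and Hilburn on chordal arrangements \cite{BH}, which extends that of Bezrukavnikov \cite{Bez}. They keep the differential of the model, dualize it to a Lie algebra with quadratic-linear relations, and approximate the model by the standard complexes of the nilpotent quotients of this Lie algebra. Their comparison theorem is rational, and we do not use it. We show instead that a similar two-step standard complex works integrally: its multilinear cocycles modulo $k$ define cohomology classes of the braid group (Proposition \ref{detectprop}). Divided powers then supply cocycles which take the value $\pm1$ on certain tori. A separate argument shows that these tori are rationally trivial (Proposition \ref{torsionprop}).

Several ingredients have precedents. The projection onto classes involving every point is the one used for $\mathrm{FI}\sharp$-modules in \cite{CEF}, and adding orbiting pairs of points is the secondary stabilization of Miller and Wilson \cite{MW}. Heisenberg quotients of surface braid groups are well known; see for example \cite{BPS}. The multilinear complex that we study is, up to a sign twist, part of a Littlewood complex, whose homology in characteristic zero was computed by Sam, Snowden, and Weyman \cite{SSW}. Lemma \ref{matchinglemma} is a small case of their computation, for which we give a direct proof. Kurano \cite{Kur} found a related dependence on the characteristic in the syzygies of Pfaffians.

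In Section 2, we fix notation, recall the cohomology in the planar case, and define our tori. In Section 3, we prove that these tori have finite order in homology. In Section 4, which does not depend on Section 3, we construct the classes that detect them. In Section 5, we combine the two results and work out the smallest example.

\section{Cohomology}

In this section, we collect the standard facts that we need, and we introduce the homology classes studied in the rest of the paper.

\subsection{Definitions}

Let $\Sigma$ be a closed oriented surface of genus $g\geq1$, and let $S$ be the complement of a finite, possibly empty, subset of $\Sigma$. For a simple graph $\Gamma=(\V,\E)$, the complement of the \textbf{graphic arrangement} of $\Gamma$ is
$$X_\Gamma(S)=\{z\in S^\V\ |\ z_v\neq z_w\text{ for all }vw\in\E\}.$$
For the complete graph on a set $V$, we write $\Conf_V(S)$. All vertex sets will be totally ordered.

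Let $D\subset\C$ be a closed disc from whose interior we have removed $g$ open round discs with disjoint closures. We call these the \textbf{holes}, and we denote their centers by $o_1,\dots,o_g$. For each $i$, attach a band to $D$, respecting orientations, which joins the boundary of the $i$th hole to the outer circle. The result is a compact surface $F$ of genus $g$ with one boundary component. We fix an embedding $F\subset S$.

Let $H=H_1(\Sigma,\Z)$. The loops around the holes give classes $a^1,\dots,a^g\in H$, which we extend to a symplectic basis $a^i,b^i$. Let $x^i,y^i$ be the dual basis of $H^1(\Sigma,\Z)$, and let $p=x^1y^1$. A subscript $v$ indicates pullback from the $v$th factor of a product. Put
$$\omega_{vw}=\sum_{i=1}^g\left(x^i_vy^i_w+x^i_wy^i_v\right).$$
The class of the diagonal $\{z_v=z_w\}$ in $\Sigma^\V$ is $p_v+p_w-\omega_{vw}$, and it restricts to zero on the complement of that diagonal. Hence
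\begin{equation}\label{diagonal}
\omega_{vw}=p_v+p_w\quad\text{in }H^2(X_\Gamma(S),\Z)\text{ for every }vw\in\E.
\end{equation}

\subsection{Planar Surfaces}

The inclusions $\Conf_V(\Int D)\subset\Conf_V(D)\subset\Conf_V(\C\setminus\{o_1,\dots,o_g\})$ are homotopy equivalences. Let $O(V)$ be the rational cohomology ring of these spaces. It contains the degree one classes
$$x^i_v=\left[\frac{d\log(z_v-o_i)}{2\pi\sqrt{-1}}\right]\qquad\text{and}\qquad G_{vw}=G_{wv}=\left[\frac{d\log(z_v-z_w)}{2\pi\sqrt{-1}}\right].$$
The following is the usual non-broken circuit basis.

\begin{lemma}\label{basislemma}
The ring $O(V)$ has a basis consisting of the products $\prod_{v\in V}\gamma_v$, where
$$\gamma_v\in\{1\}\cup\{x_v^1,\dots,x_v^g\}\cup\{G_{uv}\ |\ u<v\}.$$
\end{lemma}
\begin{proof}
Forgetting the largest vertex $v$ is a fiber bundle whose fiber is a punctured plane \cite{FN}. The possible values of $\gamma_v$ restrict to a basis for the cohomology of the fiber. Apply the Leray--Hirsch theorem and induction.
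\end{proof}

For $V'\subseteq V$, we identify $O(V')$ with a subring of $O(V)$ by forgetting points. We will picture a basis monomial as a forest whose nodes are the elements of $V$ and the holes. The factor $x_v^i$ joins $v$ to the $i$th hole, and the factor $G_{uv}$ joins $v$ to $u$. Each component contains either one hole or one vertex with $\gamma_v=1$, but not both. So a monomial of degree $d$ has exactly $|V|-d$ components without a hole.

\subsection{Tori}

A \textbf{pattern} of type $(k,m)$ is a tuple $\pat=(K_1,\dots,K_g,M)$, where each $K_i$ is a set of $k$ vertices, $M$ is a set of $m$ pairs of vertices, and all of these sets and pairs are disjoint. Their union $V$ is the \textbf{support} of $\pat$. We always write
$$d=gk+m,\qquad\text{so that}\qquad |V|=gk+2m=2d-gk.$$

A pattern determines a map $\tau:(S^1)^d\to\Conf_V(D)$ as follows. The points of $K_i$ move independently on $k$ concentric circles close to the $i$th hole. For each pair in $M$, choose a small closed disc in $D$, disjoint from the other discs and from the circles. One point of the pair stays at the center of this disc, and the other moves along its boundary.

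Let $t(\pat)\in H_d(\Conf_V(D),\Z)$ be the image of the fundamental class. If $V\subseteq\V$, then we can park the remaining points at distinct places in $S\setminus F$. This gives classes in the homology of $\Conf_\V(S)$ and of $X_\Gamma(S)$, which we also call $t(\pat)$.

\begin{lemma}\label{forgetlemma}
If $j$ is in the support of $\pat$, then forgetting the point $j$ sends $t(\pat)$ to zero.
\end{lemma}
\begin{proof}
If $j$ is a moving point, then the composite of $\tau$ with the forgetful map is independent of one circle factor. If $j$ is the center of a disc, then the same is true after we contract the orbit of its partner inside that disc.
\end{proof}

\section{Rational Vanishing}

In this section, we will show that $t(\pat)$ has finite order in the homology of $\Conf_V(F)$ when $m$ is large. The bands impose linear equations on the restriction to $D$ of any cohomology class. We will check that in the relevant degree these equations have no solution involving all of the points.

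\subsection{Relations from the Bands}

For $j\in V$ and $1\leq i\leq g$, we define ring homomorphisms
$$\rho_j,\ \rho_j^i:O(V)\to O(V\setminus j)\subseteq O(V).$$
Each is induced by a map $\Conf_{V\setminus j}(\Int D)\to\Conf_V(D)$ which places the point $j$ at a fixed position $o\in\partial D$. For $\rho_j$, we take $o$ on the outer circle, and for $\rho_j^i$, we take $o$ on the boundary of the $i$th hole.

Both homomorphisms fix the generators not involving $j$ and kill $x_j^1,\dots,x_j^g$. Moreover,
$$\rho_j(G_{jl})=0\qquad\text{and}\qquad\rho_j^i(G_{jl})=x_l^i.$$
Indeed, in the first case $z_l-o$ stays in an open half-plane, and in the second case the segment from $o$ to $o_i$ misses $\Int D$.

The $\rho_j$ are commuting idempotents. The product $P=\prod_{j\in V}(1-\rho_j)$ is the projection onto the span of the basis monomials that involve every vertex.

\begin{lemma}\label{bandlemma}
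If $c\in O(V)$ is the restriction of a class in $H^*(\Conf_V(F),\Q)$, then $\rho_j^i(Pc)=0$ for all $i$ and $j$.
\end{lemma}
\begin{proof}
The core of the $i$th band is a path in $F\setminus\Int D$ from the outer circle to the boundary of the $i$th hole. Moving $j$ along this path shows that $(\rho_j^i-\rho_j)c=0$. One checks on generators that $\rho_j^i$ commutes with $\rho_l$ for $l\neq j$, and that $\rho_j^i\rho_j=\rho_j$. Since $\rho_jP=0$, we get
\[\rho_j^iPc=(\rho_j^i-\rho_j)Pc=\prod_{l\neq j}(1-\rho_l)\,(\rho_j^i-\rho_j)c=0.\qedhere\]
\end{proof}

\subsection{Matchings}

Consider the exterior algebra over $\Q$ on symbols $x_v$ and $G_{vw}=G_{wv}$. Let $\partial_j$ be the degree zero derivation that sends $G_{jl}$ to $x_l$ for each $l$ and kills all other generators. We write $G_M$ and $x_K$ for the products indexed by a set of pairs $M$ and a set of vertices $K$.

We will use Littlewood's decomposition \cite[I.5, Example 9]{Mac}. For a complex vector space $W$, the highest weights occurring in $\bigwedge^r(\bigwedge^2W)$ are partitions of the Frobenius form
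$$\mu=(\alpha_1-1,\dots,\alpha_h-1\ |\ \alpha_1,\dots,\alpha_h),\qquad \alpha_1>\dots>\alpha_h\geq1,\qquad\textstyle\sum\alpha_i=r.$$
For $r>0$ we have $\mu_1=\alpha_1$. Hence, in all cases,
\begin{equation}\label{littlewood}
r\leq\tbinom{\mu_1+1}{2}.
\end{equation}

\begin{lemma}\label{matchinglemma}
Let $|V|=2r+s$. Let $f$ be a nonzero linear combination of monomials $G_Mx_K$, where $|K|=s$ and $M$ is a partition of $V\setminus K$ into $r$ pairs. If $\partial_jf=0$ for all $j\in V$, then $r\leq\binom{s+1}{2}$.
\end{lemma}
\begin{proof}
We may assume that $r>0$ and $V=\{1,\dots,n\}$. Let $W$ be a complex vector space with basis $e_1,\dots,e_n$. Send the monomial $G_{u_1w_1}\cdots G_{u_rw_r}x_{l_1}\cdots x_{l_s}$ to
$$\sgn(u_1,w_1,\dots,u_r,w_r,l_1,\dots,l_s)\ (e_{u_1}\wedge e_{w_1})\wedge\dots\wedge(e_{u_r}\wedge e_{w_r})\otimes e_{l_1}\cdots e_{l_s}.$$
This is a well-defined injection of the span of such monomials into $\bigwedge^r(\bigwedge^2W)\otimes\Sym^sW$. We regard the target as the space of homogeneous polynomial maps $\phi:W^*\to\bigwedge^r(\bigwedge^2W)$ of degree $s$.

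There is a similar injection for monomials on $V\setminus j$. By writing the pair containing $j$ last, with $u_r=j$, we see that $\partial_j$ corresponds to contracting $\phi(\xi)$ with $e_j^*\wedge\xi$, up to a sign depending only on $j$ and $r$. So $f$ gives a nonzero solution of the equations
$$\iota_{\eta\wedge\xi}\,\phi(\xi)=0\qquad\text{for all }\xi,\eta\in W^*.$$

The solutions form a representation of $\GL(W)$, so there is a solution $\phi$ which is a highest weight vector. Its weight is a partition $\lambda$. The Borel orbit of $e_1^*$ is dense in $W^*$, and hence $\phi(e_1^*)\neq0$. By the equations, $\phi(e_1^*)$ lies in $\bigwedge^r(\bigwedge^2W')$, where $W'$ is spanned by $e_2,\dots,e_n$.

Since $\phi(e_1^*)$ is the coefficient of $e_1^s$ in $\phi$, it has weight $(\lambda_1-s,\lambda_2,\dots,\lambda_n)$. Therefore $\lambda_1=s$. The group $\GL(W')$ fixes $e_1^*$, so $\phi(e_1^*)$ is a highest weight vector for $\GL(W')$, of weight $(\lambda_2,\dots,\lambda_n)$. As $\lambda_2\leq s$, the result follows from \eqref{littlewood}.
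\end{proof}

\subsection{Classes of Finite Order}

\begin{proposition}\label{torsionprop}
Let $\pat$ be a pattern of type $(k,m)$ with support $V$, where $k\geq1$ and $m>\max\{gk,\binom{k+1}{2}\}$. Then $t(\pat)$ has finite order in $H_d(\Conf_V(F),\Z)$, and hence in $H_d(X_\Gamma(S),\Z)$ for every graph $\Gamma$ with $V\subseteq\V$.
\end{proposition}
\begin{proof}
Let $c\in O(V)$ be the restriction of a class in $H^d(\Conf_V(F),\Q)$. We must show that $c$ vanishes on $t(\pat)$. The difference $c-Pc$ is a sum of elements of the subrings $O(V\setminus j)$, so it vanishes on $t(\pat)$ by Lemma \ref{forgetlemma}. Thus it suffices to prove that $Pc=0$. Suppose otherwise.

In the forest of a basis monomial, call a component a \textbf{dimer} if it consists of two vertices and no hole. Call a vertex an \textbf{$i$-leaf} if it is joined to the $i$th hole and to nothing else. Up to sign, each basis monomial factors uniquely as
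$$G_N\,x^1_{J_1}\cdots x^g_{J_g}\,\nu,$$
where $N$ is the set of dimers, $J_i$ is the set of $i$-leaves, and $\nu$ is a basis monomial on the remaining vertices that has no dimers or $i$-leaves. Conversely, every such product on disjoint sets of vertices is a basis monomial up to sign.

Consider the effect of $\rho_j^i$ on this monomial. If $j$ lies in a dimer $\{j,l\}$, then $G_{jl}$ is replaced by $x_l^i$. One dimer disappears, $l$ becomes an $i$-leaf, and nothing else changes. If $j$ lies in no dimer, then the result is $G_N$ times an element involving only the vertices outside of $N$. Every term in its basis expansion then has at least $|N|$ dimers.

Among the monomials occurring in $Pc$, choose one with the smallest number $r$ of dimers, and factor it as above. Choose $i$ so that $s=|J_i|$ is as small as possible. Let $V_0$ be the union of $J_i$ and the dimers. The terms of $Pc$ that have $r$ dimers, the same factor $\nu$, and the same sets $J_{i'}$ for $i'\neq i$ add up to
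$$f\cdot\prod_{i'\neq i}x^{i'}_{J_{i'}}\cdot\nu,$$
where $f$ is a nonzero combination of monomials $G_{N'}x^i_{J'}$ on $V_0$ with $|N'|=r$ and $|J'|=s$.

Let $j\in V_0$. By the minimality of $r$, the terms of $\rho_j^i(Pc)$ that have $r-1$ dimers, the factor $\nu$, and these sets $J_{i'}$ add up to $(\partial_jf)\cdot\prod_{i'\neq i}x^{i'}_{J_{i'}}\cdot\nu$, where we read $x_l$ as $x_l^i$. Hence $\partial_jf=0$ by Lemma \ref{bandlemma}. Lemma \ref{matchinglemma} now gives $r\leq\binom{s+1}{2}$.

Finally, we count vertices. The chosen monomial has $|V|-d=m$ components without a hole, and none of them is a single vertex. So $m-r$ of them have at least three vertices, and
$$gk+2m=|V|\geq2r+3(m-r)+gs.$$
This says that $m-r\leq g(k-s)$. In particular $0\leq s\leq k$, and
$$m\leq\tbinom{s+1}{2}+g(k-s).$$
The right side is a convex function of $s$, so it is at most $\max\{gk,\binom{k+1}{2}\}$. This contradicts the hypothesis on $m$.
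\end{proof}

\section{Quadratic-Linear Duality over the Integers}

In this section, we construct cohomology classes modulo $k$ that do not vanish on our tori. We find them first in a standard complex, then lift them to a nilpotent group, and finally pull them back to the braid group.

\subsection{A Two-Step Quotient}

The rational model of a graphic arrangement has a generator for each edge, whose differential is the class of the corresponding diagonal. In the dual Lie algebra of \cite[Section 5]{BH}, the term $\omega_{vw}$ of this differential becomes a quadratic-linear relation: up to sign, $[a^i_v,b^i_w]$ is the generator $c_{vw}$ dual to the edge $vw$. Our Lie ring shares these relations and has all other brackets zero.

Let $\Gamma_0=(V,E)$ be a simple graph. Define a Lie ring $H^V\oplus\Z^E$ in which the basis elements $c_e$ of $\Z^E$ are central. If $h$ and $h'$ lie in the copies of $H$ indexed by $v$ and $w$, then their bracket is $(h\cdot h')c_{vw}$ when $vw\in E$, and it is zero otherwise. With a suitable sign convention, the \textbf{standard complex} of this Lie ring is
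$$\Omega(\Gamma_0)=\textstyle\bigwedge_\Z(x_v^i,y_v^i,G_e\ |\ v\in V,\ e\in E,\ 1\leq i\leq g),$$
with $dx_v^i=dy_v^i=0$ and $dG_{vw}=\omega_{vw}$.

The corresponding group $N(\Gamma_0)$ is the set $H^V\times\Z^E$ with the multiplication
$$(h,c)(h',c')=\Big(h+h',\ c+c'+\sum_{vw\in E,\ v<w}(h_v\cdot h'_w)\,c_{vw}\Big).$$
It is a central extension of $H^V$ by $\Z^E$, and the components of its extension class are the $\omega_e$. Consider its Lyndon--Hochschild--Serre spectral sequence with coefficients in $\Z/q$. Up to an overall sign in the differential, we have
$$(E_2,d_2)=\Omega(\Gamma_0)\otimes\Z/q,$$
where $x_v^i$ and $y_v^i$ have bidegree $(1,0)$ and $G_e$ has bidegree $(0,1)$.

\begin{lemma}\label{survivelemma}
Let $|V|=s+2m$. Suppose that $z\in E_2^{s,m}$ satisfies $d_2z=0$, and that every monomial of $z$ involves every vertex. Then $z$ is a permanent cycle.
\end{lemma}
\begin{proof}
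For $v\in V$, setting $h_v$ and the coordinates $c_e$ with $v\in e$ equal to zero is an endomorphism of the extension $N(\Gamma_0)$. It induces an endomorphism $\epsilon_v$ of the spectral sequence. On $E_2$, this kills the monomials involving $v$ and fixes the others.

The operator $Q=\prod_v(1-\epsilon_v)$ commutes with all of the differentials and fixes $z$. A monomial of bidegree $(s',m')$ involves at most $s'+2m'$ vertices, so $Q$ is zero in this bidegree, on every page, whenever $s'+2m'<|V|$. For $r\geq3$, the element $d_rz$ has bidegree $(s+r,m-r+1)$, and
$$(s+r)+2(m-r+1)=|V|+2-r<|V|.$$
Hence $d_rz=d_rQz=Qd_rz=0$.
\end{proof}

\subsection{Cocycles}

If $\pat=(K_1,\dots,K_g,M)$ is a pattern with $M\subseteq E$, then its \textbf{monomial} is the element $x^1_{K_1}\cdots x^g_{K_g}G_M$ of $\Omega(\Gamma_0)$.

\begin{lemma}\label{cocyclelemma}
Let $k\geq2$ and $m\geq1$. Let $\Gamma_0$ be the complete bipartite graph on $V=A\sqcup B$, where $|A|=m+g(k-1)$ and $|B|=m+g$. Consider the patterns of type $(k,m)$ with support $V$ such that $M\subseteq E$ and each $K_i$ contains exactly one element of $B$. For a suitable choice of signs, the sum $z$ of their monomials satisfies $dz\equiv0\pmod k$.
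\end{lemma}
\begin{proof}
To keep track of the signs, adjoin to $\Omega(\Gamma_0)$ graded-commuting variables $\sigma_v$ with $\sigma_v^2=0$ and $d\sigma_v=0$. We take $\sigma_v$ to be odd for $v\in A$ and even for $v\in B$. The resulting ring is torsion-free. With $u$ running over $A$ and $w$ over $B$, put
\begin{gather*}
X_i=\sum_u\sigma_ux_u^i,\qquad Y_i=\sum_u\sigma_uy_u^i,\qquad \Theta=\sum_{u,w}\sigma_u\sigma_wG_{uw},\\
\Psi_i=\sum_w\sigma_wx_w^i,\qquad \Phi_i=\sum_w\sigma_wy_w^i.
\end{gather*}
The elements in the first row are even, and those in the second row are odd. We have
$$d\Theta=-\sum_{i,u,w}\sigma_u\sigma_w(x_u^iy_w^i+x_w^iy_u^i)=\sum_i(Y_i\Psi_i-X_i\Phi_i).$$

Since $X_i$ and $\Theta$ are sums of even elements of square zero, their divided powers $X_i^{(j)}=X_i^j/j!$ and $\Theta^{(j)}=\Theta^j/j!$ are integral. Expanding them gives
$$\Theta^{(m)}\prod_{i=1}^gX_i^{(k-1)}\Psi_i=\Big(\prod_{v\in V}\sigma_v\Big)z,$$
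where $z$ is a signed sum as in the statement. The differential of the left side is
$$\Theta^{(m-1)}\sum_{j=1}^g(Y_j\Psi_j-X_j\Phi_j)\prod_{i=1}^gX_i^{(k-1)}\Psi_i.$$
This is divisible by $k$, because $\Psi_j^2=0$ and $X_jX_j^{(k-1)}=kX_j^{(k)}$.
\end{proof}

Modulo two, there is a smaller cocycle.

\begin{lemma}\label{cocycletwo}
Let $\Gamma_0$ be the complete graph on a set $V$ with $|V|=g+2m$. The sum $z$ of the monomials of all patterns of type $(1,m)$ with support $V$ satisfies $dz\equiv0\pmod2$.
\end{lemma}
\begin{proof}
Each term of $dz$ has the form $G_{M'}\,x_u^ix_v^iy_w^i\prod_{i'\neq i}x^{i'}_{K_{i'}}$. It arises exactly twice: once from $M=M'\cup\{uw\}$ and $K_i=\{v\}$, and once from $M=M'\cup\{vw\}$ and $K_i=\{u\}$.
\end{proof}

\subsection{Maps from Braid Groups}

Let $\Gamma=(\V,\E)$ contain $\Gamma_0=(V,E)$ as a subgraph, and let $\pi=\pi_1X_\Gamma(S)$. The inclusion into $\Sigma^\V$ gives a homomorphism $\pi\to H^\V$. We compose it with a linear map $H^\V\to H^V$ to obtain $\psi:\pi\to H^V$, in each of the following two situations.
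\begin{enumerate}[(a)]
\item The surface $S$ is not closed. We use the projection $H^\V\to H^V$.
\item The surface $S$ is arbitrary, and $\Gamma_0$ is the complete bipartite graph on $A\sqcup B$. There are two further vertices $0,0'\in\V\setminus V$, and $\Gamma$ contains all edges between $A\cup\{0\}$ and $B\cup\{0'\}$. We use the map whose coordinates are $h_u-h_0$ for $u\in A$ and $h_w-h_{0'}$ for $w\in B$.
\end{enumerate}

\begin{lemma}\label{liftlemma}
In both situations, $\psi$ lifts to a homomorphism $\varphi:\pi\to N(\Gamma_0)$. For $vw\in E$, any such lift sends a loop in which $w$ makes one small turn around $v$, while all other points stay fixed and distinct, to $c_{vw}^{\pm1}$.
\end{lemma}
\begin{proof}
The map $H^2(\pi,\Z)\to H^2(X_\Gamma(S),\Z)$ is injective. So a lift exists provided that each $\omega_e$, for $e\in E$, pulls back to zero on $X_\Gamma(S)$. In situation (a), this follows from \eqref{diagonal}, because $p$ restricts to zero on $S$. In situation (b), the class of the edge $uw$ pulls back to
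$$\omega_{uw}-\omega_{u0'}-\omega_{0w}+\omega_{00'}=(p_u+p_w)-(p_u+p_{0'})-(p_0+p_w)+(p_0+p_{0'})=0.$$

For the second statement, choose simple closed curves $\alpha$ and $\beta$ in $F$ that cross exactly once. Let $v$ move on $\alpha$ and $w$ on $\beta$, with the other points fixed at distinct places off these curves. This torus in $S^\V$ meets the diagonal $\{z_v=z_w\}$ transversally in one point, and it meets no other diagonal. Removing a small disc around that point shows that a meridian of the diagonal is the commutator of two loops. Their images under $\psi$ are $[\alpha]$ in the coordinate $v$ and $[\beta]$ in the coordinate $w$. By the multiplication in $N(\Gamma_0)$, this meridian maps to $c_{vw}^{\pm1}$.

The part of $\{z_v=z_w\}$ lying on no other diagonal is a configuration space of $S$, and so it is connected. Thus all of its meridians are conjugate up to inversion. Since $c_{vw}$ is central, we are done.
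\end{proof}

\begin{proposition}\label{detectprop}
Assume that we are in situation \emph{(a)} or \emph{(b)}. Let $z\in\Omega(\Gamma_0)$ be a linear combination of monomials of patterns of type $(k,m)$ with support $V$, and suppose that $dz\equiv0\pmod q$. Then there is a class $\zeta\in H^d(X_\Gamma(S),\Z/q)$ with the following property. For each pattern $\pat$ of type $(k,m)$ with support $V$ and $M\subseteq E$, the value of $\zeta$ on $t(\pat)$ is, up to sign, the coefficient in $z$ of the monomial of $\pat$.
\end{proposition}
\begin{proof}
By Lemma \ref{survivelemma}, $z$ is a permanent cycle of bidegree $(gk,m)$. Choose a class in $H^d(N(\Gamma_0),\Z/q)$ of filtration at least $gk$ whose image in $E_\infty^{gk,m}$ is the class of $z$. Let $\zeta$ be its pullback to $X_\Gamma(S)$ by $\varphi$.

Write $K=K_1\cup\dots\cup K_g$. The torus of $\pat$ gives a homomorphism $\Z^K\oplus\Z^M\to N(\Gamma_0)$. By Lemma \ref{liftlemma}, it sends the generator indexed by $e\in M$ to $c_e^{\pm1}$. The generator indexed by $v\in K_i$ goes to a lift of the element $a^i$ in the coordinate $v$. We thus have a morphism of extensions
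$$\begin{array}{ccccc}
\Z^M&\longrightarrow&\Z^K\oplus\Z^M&\longrightarrow&\Z^K\\
\downarrow&&\downarrow&&\downarrow\\
\Z^E&\longrightarrow&N(\Gamma_0)&\longrightarrow&H^V.
\end{array}$$

The spectral sequence of the top row degenerates, and its only nonzero term of total degree $d$ is $E_2^{gk,m}=H^d((S^1)^d,\Z/q)$. So the value of $\zeta$ on $t(\pat)$ is computed by the image of $z$ in this term. The map on $E_2$ kills $x_v^i$ unless $v\in K_i$, and it kills $G_e$ unless $e\in M$. It sends the monomial of $\pat$ to the orientation class, up to sign. The monomials of all other patterns of the same type are therefore killed, and the result follows.
\end{proof}

\section{Topology of $X_\Gamma(S)$}

We now put the two halves together. We first treat torsion of arbitrary order, and then we turn to the prime two. We will use the fact that every quotient of a finite abelian group is isomorphic to one of its subgroups.

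\subsection{Torsion of Every Order}

\begin{theorem}\label{mainthm}
Let $S$ be a connected orientable surface of finite type and genus $g\geq1$. Let $k\geq2$ and $m>\max\{gk,\binom{k+1}{2}\}$, and put $d=gk+m$.
\begin{enumerate}
\item If $\Gamma$ contains a complete bipartite subgraph with parts of sizes $m+g(k-1)+1$ and $m+g+1$, then $H_d(X_\Gamma(S),\Z)$ has an element of order $k$.
\item For $n\geq2$, the group $H_d(\Conf_n(S),\Z)$ has a subgroup isomorphic to $(\Z/k)^{\binom{n-2}{2d-gk}}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Write the two parts as $A\cup\{0\}$ and $B\cup\{0'\}$, so that we are in situation (b). Let $z$ be the element of Lemma \ref{cocyclelemma}, and let $\pat$ be one of the patterns occurring in it. By Proposition \ref{detectprop}, there is a class $\zeta\in H^d(X_\Gamma(S),\Z/k)$ with $\zeta(t(\pat))=\pm1$. By Proposition \ref{torsionprop}, $t(\pat)$ has finite order. Its order is therefore a multiple of $k$.

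(2) Fix two of the points, and call them $0$ and $0'$. For each set $V$ of $2d-gk$ other points, choose a decomposition $V=A\sqcup B$ and a pattern $\pat_V$ as in (1). Let $\zeta_V$ be the class that detects $t(\pat_V)$ on $\Conf_{V\cup\{0,0'\}}(S)$, pulled back to $\Conf_n(S)$. Then $\zeta_V(t(\pat_V))=\pm1$.

If $V'\neq V$, then some point of $V'$ is forgotten by the projection to $\Conf_{V\cup\{0,0'\}}(S)$. Thus $\zeta_V(t(\pat_{V'}))=0$ by Lemma \ref{forgetlemma}. The classes $t(\pat_V)$ generate a finite group by Proposition \ref{torsionprop}, and the $\zeta_V$ map this group onto $(\Z/k)^{\binom{n-2}{2d-gk}}$.
\end{proof}

\begin{corollary}
If $S$ has positive genus, then for every finite abelian group $B$ there is a degree $d$ such that $B$ embeds in the $d$th integral homology of the pure braid group of $S$ on $n$ strands, for all large $n$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{mainthm}(2) with $k\geq2$ a multiple of the exponent of $B$.
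\end{proof}

Together with the results in genus zero recalled in the introduction, this gives a classification.

\begin{corollary}
Let $S$ be a connected orientable surface of finite type. The homology of $\Conf_n(S)$ is torsion-free for all $n$ if and only if $S$ is a punctured sphere. Its torsion has exponent bounded independently of $n$ if and only if $S$ has genus zero.
\end{corollary}

\subsection{Torsion of Order Two}

\begin{theorem}\label{twothm}
Suppose that $S$ has genus $g\geq1$ and is not closed. For every $d>2g$, the group $H_d(\Conf_n(S),\Z)$ has a subgroup isomorphic to $(\Z/2)^{\binom{n}{2d-g}}$.
\end{theorem}
\begin{proof}
Put $m=d-g$, so that $m>g$. For each set $V$ of $2d-g$ points, choose a pattern $\pat_V$ of type $(1,m)$ with support $V$. The class $t(\pat_V)$ has finite order by Proposition \ref{torsionprop} with $k=1$. Lemma \ref{cocycletwo} and Proposition \ref{detectprop}, in situation (a), give a class in $H^d(\Conf_V(S),\Z/2)$ that is nonzero on it. We finish as in the proof of Theorem \ref{mainthm}(2).
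\end{proof}

\begin{corollary}\label{toruscor}
Let $T$ be the torus, and let $d\geq3$. Then $H_d(\Conf_n(T),\Z)$ has a subgroup isomorphic to $(\Z/2)^{\binom{n-1}{2d-1}}$, and
$$\lim_{n\to\infty}\frac{\dim H_d(\Conf_n(T),\Z/2)}{\dim H_d(\Conf_n(T),\Q)}=\infty.$$
\end{corollary}
\begin{proof}
Translation gives a homeomorphism $\Conf_n(T)\cong T\times\Conf_{n-1}(T\setminus0)$, so the first statement follows from Theorem \ref{twothm}. By the universal coefficient theorem, the numerator is then at least $\binom{n-1}{2d-1}$. The denominator grows as a polynomial in $n$ of degree exactly $2d-2$ by \cite{Pag}.
\end{proof}

\begin{remark}
We have not determined the exact order of $t(\pat)$, nor the least number of points for which torsion of a given order appears. For fixed $g$, Theorem \ref{mainthm} produces an element of order $k$ with $k^2+O(k)$ points.
\end{remark}

The smallest case can be checked by hand, and it shows where the number two comes from.

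\begin{example}
Let $S$ be the once-punctured torus, and let $V=\{1,\dots,5\}$. A pattern of type $(1,2)$ describes one point that goes around the curve $a^1$, together with two orbiting pairs. There are fifteen such patterns. They correspond to the pairs $\{e,e'\}$ of disjoint two-element subsets of $V$, that is, to the edges of the Petersen graph.

Take a linear combination $z$ of their monomials, with coefficients in a commutative ring. Let $\lambda(e,e')$ be the coefficient of $G_eG_{e'}x_v$, where $v$ is the remaining point. The generators anticommute, so
$$\lambda(e,e')=-\lambda(e',e).$$
If $V\setminus e=\{j,u,v\}$, then the coefficient of $G_ey_jx_ux_v$ in $dz$ is $\pm(\lambda(e,ju)-\lambda(e,jv))$. Hence $z$ is a cocycle exactly when $\lambda(e,e')$ depends only on $e$.

A cocycle is therefore a function on the vertices of the Petersen graph that changes sign along every edge. This graph is connected and contains a cycle of length five, so such a function is a constant $\kappa$ with $2\kappa=0$. There is no nonzero solution over $\Q$, as Lemma \ref{matchinglemma} predicts. Over $\Z/2$, the unique nonzero solution is the cocycle of Lemma \ref{cocycletwo}. By Propositions \ref{torsionprop} and \ref{detectprop}, each of the fifteen tori has finite even order in $H_3(\Conf_5(S),\Z)$, and so $H_3(\Conf_6(T),\Z)$ has an element of order two.
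\end{example}

\end{document}
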